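\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\numberwithin{Theorem}{section}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\CH}{{\mathcal H}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\title{Smooth Approximation of Monge--Amp\`ere Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  A function is called Monge--Amp\`ere when the graph of its
  differential can be completed to a Lagrangian integral cycle of
  locally finite mass. Fu conjectured that every such function is a
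  limit of smooth functions whose differentials have graphs of locally
  bounded volume. We prove that the conjecture is true in dimension
  two and false in every dimension greater than two. The obstruction
  comes from Crofton's formula and the stability of barcodes. In
  dimension three the Lagrangian cycle can overlook infinitely many
  bars, while in the plane it sees almost every local extremum.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and main results}
\label{sec:intro+results}

\subsection{Introduction}
\label{sec:intro}
The subject of this paper is the approximation of singular Lagrangian
graphs by smooth ones with control of the volume. For a smooth
function the graph of the differential is a Lagrangian submanifold of
the cotangent bundle. Fu \cite{Fu89} singled out the non-smooth
functions for which this graph still makes sense as a Lagrangian
integral cycle, and named them Monge--Amp\`ere functions. The class was
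later enlarged by Jerrard \cite{Je08,Je10}. It underlies the theory of
normal cycles, curvature measures and kinematic formulas for singular
sets; see \cite{Fu94,FPR}.

The standard way to show that a function is Monge--Amp\`ere is to
approximate it by smooth functions whose graphs have locally bounded
volume and to apply the Federer--Fleming compactness theorem. Functions
admitting such an approximation are called strongly approximable. Fu
suggested in \cite{Fu11} that there are no other Monge--Amp\`ere
functions, and Fu and Scott \cite{FS} describe this as a fundamental
conjecture. It has been confirmed for particular classes of functions,
most notably for differences of convex functions by Pokorn\'y and Rataj
\cite{PR}. (See \cite{CSC} for a recent counterpart for sets.) In the
plane, smooth and piecewise linear approximations are known to be
interchangeable; \cite{BK,FS}. We know of no published result deciding
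the conjecture in any dimension $n\geq 2$. Here we decide it in all
dimensions.

Our starting point is an idea of \c Cineli, Ginzburg and G\"urel
\cite{CGG}. By Crofton's formula, the volume of a Lagrangian submanifold
bounds the average number of its intersections with the members of a
family of Lagrangians, a tomograph. The number of intersections in turn
bounds the number of bars in a barcode, and long bars survive a very
weak passage to the limit. In \cite{CGG} this yields lower
semi-continuity of the volume. Integral geometry was also combined with
the stability of persistence in \cite{CSE}.

We apply the idea to a limit which is only a current. A current counts
intersections with signs, so two endpoints of bars can cancel when they
are located at the same point. Such endpoints contribute nothing to the
mass of the current, but every smooth approximation has to pay for
them. We show that in dimension three the cancellation can occur
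infinitely often at a finite total cost. In dimension two we show that
local extrema essentially never cancel, and this turns out to be enough to
construct an approximation.

\subsection{Main results}
\label{sec:results}
Let $U\subset\R^n$ be open. We write $(x,p)$ for the coordinates on
$T^*U=U\times\R^n$, $\pi$ for the projection to $U$ and $\omega$ for
the symplectic form. A function $f\in W^{1,1}_{\loc}(U)$ is
\emph{Monge--Amp\`ere} if there is a locally integral $n$-current
$\D(f)$ in $T^*U$, the \emph{differential cycle} of $f$, such that
\begin{itemize}
\item[(MA1)] $\p\D(f)=0$;
\item[(MA2)] $\D(f)$ is Lagrangian, i.e., it annihilates the multiples of
  $\omega$;
\item[(MA3)] $\D(f)$ has finite mass over every compact subset of $U$;
\item[(MA4)]
  $\D(f)(\varphi\,dx_1\wedge\ldots\wedge dx_n) =\int_U\varphi(x,\nabla
  f(x))\,dx$ for all $\varphi\in C^\infty_c(T^*U)$.
\end{itemize}
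These conditions determine $\D(f)$; see \cite{Fu89,Je08,Je10}. In
\cite{Fu89} the function is in addition locally Lipschitz. Our results
hold with either definition.

For $u\in C^2(U)$ and $K\subset U$, the volume of the graph of $du$
over $K$ is
$$
\vol(u;K)=\int_K\sqrt{\det\big(I+(D^2u)^2\big)}\,dx .
$$
The integrand is the Euclidean norm of the list of all minors of
$D^2u$, the empty minor being $1$. A function $f$ is \emph{strongly
approximable} if there are $f_j\in C^2(U)$ converging to $f$ in
$L^1_{\loc}$ with $\sup_j\vol(f_j;K)<\infty$ for every compact
$K\subset U$. Clearly, the functions $f_j$ can then be taken smooth.

Our first result is that Fu's conjecture holds in the plane.

\begin{Theorem}
  \label{thm:plane}
  Every Monge--Amp\`ere function on an open subset of $\R^2$ is strongly
  approximable, and the approximation can be chosen to converge locally
  uniformly.
\end{Theorem}

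The second result is that it fails as soon as one more variable is
added. Following \cite{FS}, call $f$ \emph{PL strongly approximable} if
it is an $L^1_{\loc}$-limit of piecewise linear (PL) functions whose
differential cycles have uniformly bounded mass over every compact set.

\begin{Theorem}
  \label{thm:space}
  For every $n\geq 3$ there exists a Lipschitz Monge--Amp\`ere function
  on $\R^n$ which is not strongly approximable on any neighborhood of
  the origin. This function is PL strongly approximable. For $n=3$ it
  is piecewise linear away from the origin.
\end{Theorem}

Both theorems are proved in Section \ref{sec:tomographs-barcodes},
modulo two statements established in Sections \ref{sec:example} and
\ref{sec:extrema}. For $n=1$ the derivative of a Monge--Amp\`ere
function has locally bounded variation, and mollification gives a strong
approximation. Thus we have

\begin{Corollary}
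  \label{cor:fu}
  Fu's conjecture is true in dimension $n$ if and only if $n\leq 2$.
\end{Corollary}

Fu and Scott \cite{FS} proved that for $n=2$ a function is strongly
approximable exactly when it is PL strongly approximable. They also
conjectured that every Monge--Amp\`ere function has the latter
property. Combining their theorem with ours, we obtain

\begin{Corollary}
  \label{cor:PL}
  Every Monge--Amp\`ere function of two variables is PL strongly
  approximable. For $n\geq 3$, PL strong approximability does not imply
  strong approximability.
\end{Corollary}

\begin{Remark}
  The piecewise linear version of the conjecture for $n\geq 3$ is not
  settled here. Barcodes do not obstruct it, because the cancellation we
  use is already present in the differential cycles of PL functions.
\end{Remark}

\section{Preliminaries}
\label{sec:prelim}

\subsection{Notation and conventions}
\label{sec:conv}
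Our reference for currents, slicing and the area and coarea formulas is
\cite{Fe}. We write $|E|$ for Lebesgue measure, $\CH^k$ for Hausdorff
measure and $\|T\|$ for the mass measure of a current $T$. For a
function $f$ and $q\in\R^n$, set
$$
f_q(x)=f(x)-\langle q,x\rangle .
$$
Throughout, the tomograph is the family of Lagrangian planes
$L_q=\R^n\times\{q\}$ with the measure $dq$. When $f$ is smooth, the
intersections of $L_q$ with the graph of $df$ are the critical points
of $f_q$.

Let $T=\D(f)$. Fix a rectifiable Borel set $\Sigma$ on which $T$ is
concentrated and has non-zero multiplicity, so that
$\CH^n(E\cap\Sigma)\leq\|T\|(E)$ for all Borel sets $E$. For almost all
$q$, the slice $T_q$ of $T$ by $L_q$ is an integer combination of points
of $\Sigma\cap L_q$, finite over compact subsets of $U$. We view $T_q$
as a signed measure on $U$.

If $h$ is smooth, $f+h$ is Monge--Amp\`ere and $\D(f+h)$ is the image of
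$\D(f)$ under $(x,p)\mapsto(x,p+\nabla h(x))$. Likewise, $-f$ is
Monge--Amp\`ere. It follows from (MA1), (MA3) and (MA4) that $D^2f$ is a
locally finite measure. In the plane, a function with this property has
a continuous representative (see, e.g., \cite{BKK}), and we always work
with it.

\subsection{Piecewise linear functions}
\label{sec:PL}
Let $h$ be a continuous function on $\R^3$ made of $m$ affine
pieces. The planes on which two of the pieces agree cut $\R^3$ into
cells, and $h$ is affine on each cell. Orient the cells, giving the
$3$-cells the standard orientation. Then
\begin{equation}
  \label{eq:PL}
  \D(h)=\sum_\sigma[\sigma]\times Q_\sigma ,
\end{equation}
where $Q_\sigma$ is a bounded polyhedral chain of top dimension in the
affine space $A_\sigma=\{p\mid p|_\sigma=dh|_\sigma\}$; cf.\ \cite{FS}.

Indeed, for a $3$-cell let $Q_\sigma$ be the point $\nabla h|_\sigma$,
and proceed by downward induction on $\dim\sigma$. Condition (MA1)
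prescribes $\p Q_\sigma$ as a signed sum of the chains $Q_{\sigma'}$
over the adjacent cells of the next dimension. This sum is a cycle of
codimension one in $A_\sigma$, and we fill it by a cone. The remaining
conditions are then clear. The construction shows that $Q_\sigma$ is
supported in the convex hull of the values of $\nabla h$ near $\sigma$,
and that its multiplicity and the number of cells are bounded in terms
of $m$. In particular, for a vertex $v$,
\begin{equation}
  \label{eq:vertex}
  \operatorname{mass}Q_v\leq C(m)\,
  \big|\operatorname{conv}\{\text{values of $\nabla h$ near $v$}\}\big| .
\end{equation}

\subsection{Barcodes}
\label{sec:barcodes}
Let $Q\subset\R^n$ be a closed cube; all cubes have edges parallel to
the coordinate axes. The homology over $\Z/2$ of the sublevel sets of a
continuous function $u\colon Q\to\R$ gives rise to a barcode. Denote by
$b_\eps(u)<\infty$ the number of bars longer than $\eps>0$ and by
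$b(u)=\sup_\eps b_\eps(u)\leq\infty$ the total number of bars. By the
stability theorem \cite{CSEH,CSGO},
\begin{equation}
  \label{eq:stability}
  b_\eps(u')\geq b_{\eps+2\delta}(u)
  \quad\text{whenever}\quad \|u-u'\|_{C^0}\leq\delta .
\end{equation}
Hence $b$ is lower semi-continuous in the $C^0$-topology.

For a smooth function $u$, let $N(q)$ be the total number of critical
points of the restrictions of $u_q$ to the open faces of $Q$ of all
dimensions, including the vertices and the interior. By Sard's theorem,
for almost all $q$ the function $u_q$ is Morse on the manifold with
corners $Q$. Each critical point then attaches at most one cell, and so
\begin{equation}
  \label{eq:Morse}
  b(u_q)\leq N(q).
\end{equation}

\subsection{Input from real analysis}
\label{sec:analysis}
Alexandrov's estimate (see, e.g., \cite[Lemma 9.2]{GT}) states that for
a smooth function $u$ on a $k$-dimensional cube $F$ with side $r$,
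\begin{equation}
  \label{eq:ABP}
  \max_F u\leq\max_{\p F}u+C_k\,r\Big(\int_F|\det D^2u|\Big)^{1/k}.
\end{equation}

We also need two facts about functions of two variables. The first is
due to Alberti, Bianchini and Crippa.

\begin{Lemma}[\cite{ABC}]
  \label{lemma:ABC}
  Let $W\colon\R^2\to\R$ be Lipschitz and compactly supported. For almost
  all $\sigma$, every connected component of $W^{-1}(\sigma)$ is a point
  or a rectifiable Jordan curve.
\end{Lemma}

The second is a consequence of a theorem of Bourgain, Korobkov and
Kristensen.

\begin{Lemma}
  \label{lemma:BKK}
  Let $u$ be a continuous function near a closed disk $D\subset\R^2$ such
  that $D^2u$ is a finite measure. For every $\eta>0$ there is a closed
  set $A\subset D$ such that $u|_A$ is Lipschitz and
  $|u(D\setminus A)|<\eta$.
\end{Lemma}

\begin{proof}
  After a cut-off, $u$ is compactly supported in $\R^2$. Let $E_\lambda$
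  be the open set where the maximal function of $|\nabla u|$ exceeds
  $\lambda$. Then $u$ is Lipschitz on the complement of $E_\lambda$.
  Since $\nabla u\in BV$, the one-dimensional Hausdorff content
  satisfies $\CH^1_\infty(E_\lambda)\leq C/\lambda$; see
  \cite{Ad,BKK}. By the Luzin N-property proved in \cite{BKK}, there is
  $\delta>0$ such that $|u(E)|<\eta$ whenever $\CH^1_\infty(E)<\delta$.
  It remains to take $A=D\setminus E_\lambda$ with $\lambda$ large.
\end{proof}

\section{Tomographs and barcodes}
\label{sec:tomographs-barcodes}

The obstruction to strong approximation is the following variant of the
semi-continuity argument from \cite{CGG}. The limit function is only
required to be continuous.

\begin{Theorem}
  \label{thm:Crofton}
  Let $f$ be the uniform limit of smooth functions $u_j$ on a cube
  $Q\subset\R^n$, and let $P=[-1,1]^n$. Then
  $$
  \int_P b(f_q)\,dq\leq 2^n\liminf_{j\to\infty}
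  \sum_F\int_F\big|\det D^2(u_j|_F)\big| ,
  $$
  where $F$ runs over all faces of $Q$ and a vertex contributes $1$.
\end{Theorem}

\begin{proof}
  Let $N_j(q)$ be the number of critical points associated with $u_j$ in
  Section \ref{sec:barcodes}. The critical points on a $k$-face $F$ are
  the preimages, under $\nabla(u_j|_F)$, of the projection of $q$ to the
  direction of $F$. Therefore Crofton's formula for our tomograph
  reduces to the area formula for these maps, and we have
  \begin{align*}
    \int_P b(f_q)\,dq
    &\leq\liminf_j\int_P b\big((u_j)_q\big)\,dq
    &&\text{by \eqref{eq:stability} and Fatou's lemma}\\
    &\leq\liminf_j\int_P N_j(q)\,dq
    &&\text{by \eqref{eq:Morse}}\\
    &\leq\liminf_j\sum_F 2^{\,n-\dim F}\int_F\big|\det D^2(u_j|_F)\big|
    &&\text{by the area formula.}
  \end{align*}
  This proves the theorem.
\end{proof}

The definition of strong approximability only provides convergence in
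$L^1_{\loc}$. To upgrade it we apply \eqref{eq:ABP} face by face, in the
spirit of \cite{Fu11}.

\begin{Lemma}
  \label{lemma:uniform}
  Let $f_j$ be a smooth strong approximation of a continuous function $f$
  on an open subset of $\R^3$. Then $f_j\to f$ locally uniformly.
\end{Lemma}

\begin{proof}
  Fix a compact set $K$ and a compact neighborhood $K'$ of $K$, and put
  $M=\sup_j\vol(f_j;K')$. For a small $r>0$ and $\xi\in[0,r]^3$, consider
  the cubes of the grid $\xi+r\Z^3$ which meet $K$. Averaging over $\xi$,
  we find for each $j$ a grid with edges $e$ and two-dimensional faces
  $F$ such that
  \begin{gather*}
    \sum_e\int_e|f_j-f|\leq Cr^{-2}\|f_j-f\|_{L^1(K')},\qquad
    \sum_e\int_e|(f_j|_e)''|\leq CMr^{-2},\\
    \sum_F\int_F|\det D^2(f_j|_F)|\leq CMr^{-1}.
  \end{gather*}
  With $r$ fixed, the first two bounds show that the functions $f_j$ are
  uniformly Lipschitz on the edges, and hence that the maximum of
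  $|f_j-f|$ over the edges tends to zero. Applying \eqref{eq:ABP} to
  $\pm f_j$, first on the faces and then on the cubes, we obtain
  $$
  \limsup_{j\to\infty}\max_K|f_j-f|
  \leq\mu(2r)+C\big((Mr)^{1/2}+rM^{1/3}\big),
  $$
  where $\mu$ is the modulus of continuity of $f$ on $K'$. Now let
  $r\to0$.
\end{proof}

Thus, to disprove the conjecture, we need a Monge--Amp\`ere function with
too many bars. Let $P_0\subset P$ be the open tetrahedron
$$
P_0=\{q\in\R^3\mid q_1>0,\ q_2>0,\ q_1+q_2+|q_3|<1\}.
$$

\begin{Theorem}
  \label{thm:example}
  There exists a Lipschitz function $f$ on $\R^3$, piecewise linear away
  from the origin, such that
  \begin{itemize}
  \item[(i)] $f$ is Monge--Amp\`ere and PL strongly approximable;
  \item[(ii)] for every cube $Q$ containing the origin in its interior,
    $b(f_q|_Q)=\infty$ for almost all $q\in P_0$.
  \end{itemize}
\end{Theorem}

This function is constructed in Section \ref{sec:example}.

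\begin{proof}[Proof of Theorem \ref{thm:space}]
  Let $n=3$ and let $f$ be as in Theorem \ref{thm:example}. Suppose that
  $f_j$ is a smooth strong approximation of $f$ near the origin. By Lemma
  \ref{lemma:uniform}, the convergence is locally uniform. Take a small
  cube $Q$ centered at the origin. Each determinant
  $\det D^2(f_j|_F)$ is a minor of $D^2f_j$. Hence the average over small
  $\xi$ of
  $$
  \sum_F\int_{F+\xi}\big|\det D^2(f_j|_{F+\xi})\big|
  $$
  is bounded independently of $j$. By Fatou's lemma, for some small $\xi$
  this sum has a finite lower limit as $j\to\infty$. Theorem
  \ref{thm:Crofton} for the cube $Q+\xi$ now contradicts (ii).

  For $n>3$, regard $f$ as a function on $\R^3\times\R^{n-3}$ independent
  of the second variable. Taking products with the zero section of
  $T^*\R^{n-3}$, we see that it is Monge--Amp\`ere and PL strongly
  approximable. Suppose that it has a strong approximation near the
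  origin. By Fubini's theorem and Fatou's lemma, the restriction of a
  subsequence to a suitable subspace $\R^3\times\{\mathrm{pt}\}$ is a
  strong approximation of $f$ on a small ball. We have just shown that
  this is impossible.
\end{proof}

Let us turn to the plane. For a Morse function of two variables, a bar
of degree zero starts at a local minimum and a bar of degree one ends at
a local maximum, apart from boundary effects. So we should expect the
extrema to control the volume, provided that the differential cycle
detects them. The next theorem, proved in Section \ref{sec:extrema},
says that it does.

\begin{Theorem}
  \label{thm:extrema}
  Let $f$ be a Monge--Amp\`ere function on $U\subset\R^2$ and
  $T=\D(f)$. For almost all $q$, the slice $T_q$ has multiplicity $\pm1$
  at every strict local extremum of $f_q$.
\end{Theorem}

To approximate $f$ we solve an obstacle problem between its sup- and
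inf-convolutions, so that no new extrema appear. These convolutions are
a standard tool (see \cite{LL}), and inserting a regular function between
a semi-convex and a semi-concave one is familiar from Ilmanen's lemma.

\begin{proof}[Proof of Theorem \ref{thm:plane}]
  Fix open sets $\Omega\Subset\Omega'\Subset U$, with $\p\Omega$ smooth,
  and $\eps\in(0,1)$. For $a\in\overline\Omega$, set
  $$
  f^+(a)=\max_{x\in\overline{\Omega'}}\Big(f(x)-\frac{|x-a|^2}{2\delta}\Big),
  \qquad
  f^-(a)=\min_{x\in\overline{\Omega'}}\Big(f(x)+\frac{|x-a|^2}{2\delta}\Big).
  $$
  We take $\delta\in(0,1)$ so small that $|f^\pm-f|<\eps$ and the extrema
  are attained only at points of $\Omega'$ within distance $\eps$ from
  $a$. The functions $f^\pm$ are Lipschitz, and
  $D^2f^+\geq-I/\delta$ and $D^2f^-\leq I/\delta$ as distributions. In
  particular, they are twice differentiable almost everywhere. Below,
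  $\vol(f^\pm;K)$ is computed with the pointwise Hessian.

  We claim that for a compact set $K\subset\Omega$ with closed
  $\eps$-neighborhood $K_\eps\subset U$,
  \begin{equation}
    \label{eq:convolution}
    \vol(f^\pm;K)\leq 4\,\|T\|\big(\pi^{-1}(K_\eps)\big).
  \end{equation}
  Indeed, if $f^+$ is differentiable at $a$, the maximum is attained only
  at $x=a+\delta\nabla f^+(a)$. This point is a strict local maximum of
  $(f-|x|^2/2\delta)_q$ with $q=-a/\delta$. Applying Theorem
  \ref{thm:extrema} to $f-|x|^2/2\delta$, we see that
  $$
  \big(a+\delta\nabla f^+(a),\,\nabla f^+(a)\big)\in\Sigma
  \quad\text{for almost all $a$.}
  $$
  Thus the graph of $\nabla f^+$ over a full-measure subset of $K$ lies
  in the image of $\Sigma\cap\pi^{-1}(K_\eps)$ under the $2$-Lipschitz
  map $(x,p)\mapsto(x-\delta p,p)$. The area formula gives
  \eqref{eq:convolution} for $f^+$. The case of $f^-$ is symmetric.

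  Next, consider the obstacles $g_1=f^+-2\eps$ and $g_2=f^-+2\eps$. They
  satisfy
  $$
  f-2\eps\leq g_1<g_2\leq f+2\eps,\qquad
  \Delta g_1\geq-2/\delta,\qquad \Delta g_2\leq2/\delta .
  $$
  There is a function $u$ with $g_1\leq u\leq g_2$ and
  $|\Delta u|\leq2/\delta$ which is harmonic on the open set
  $\{g_1<u<g_2\}$. To obtain it, as in \cite{KS}, solve
  $$
  \Delta u=\frac{2}{\delta}\big(\beta(u-g_2)-\beta(g_1-u)\big)
  $$
  in $\Omega$ with smooth boundary values between the obstacles. Here
  $\beta$ is continuous and non-decreasing, equal to $0$ on
  $(-\infty,-\eta]$ and to $1$ on $[0,\infty)$, and
  $\eta<\min(g_2-g_1)$. The maximum principle keeps the solution between
  the obstacles, and we let $\eta\to0$ along a subsequence.

  The function $u$ belongs to $W^{2,s}_{\loc}$ for all $s<\infty$. Almost
  everywhere on $\{u=g_i\}$ we have $D^2u=D^2g_i$. On the rest of
  $\Omega$ we have $\Delta u=0$, and hence $\det D^2u\leq0$. Therefore,
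  by \eqref{eq:convolution},
  \begin{equation}
    \label{eq:plus}
    \int_K|\Delta u|+(\det D^2u)_+\leq C\,\|T\|\big(\pi^{-1}(K_\eps)\big).
  \end{equation}
  For $\varphi\in C^\infty_c(\Omega)$, integration by parts gives
  \begin{gather*}
    \int\varphi|\nabla u|^2=\frac12\int u^2\Delta\varphi-\int\varphi\,u\,\Delta u,\\
    \int\varphi\det D^2u=-\frac12\int\big(\varphi_{22}u_1^2
    -2\varphi_{12}u_1u_2+\varphi_{11}u_2^2\big).
  \end{gather*}
  By \eqref{eq:plus} and $|u-f|\leq2\eps$, the first identity bounds
  $\nabla u$ in $L^2_{\loc}$. The second identity and \eqref{eq:plus}
  then bound $\det D^2u$ in $L^1_{\loc}$. Finally,
  $|D^2u|^2=(\Delta u)^2-2\det D^2u$, so $D^2u$ is bounded in
  $L^1_{\loc}$ too.

  We conclude that for every compact set $K\subset U$,
  $$
  \vol(u;K)\leq C(f,K)
  $$
  as soon as $\Omega$ contains a fixed compact neighborhood of $K$ and
  $\eps$ is small. The constant does not depend on $\Omega$, $\eps$ or
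  $\delta$. Since $\vol(\,\cdot\,;K)$ is continuous on $W^{2,2}$, we may
  mollify $u$ and cut it off near $\p\Omega$ to get a smooth function on
  $U$. Letting $\Omega$ exhaust $U$ and $\eps\to0$ yields the required
  approximation.
\end{proof}

\section{Proof of Theorem \ref{thm:example}}
\label{sec:example}

The proof has three steps. First we describe a singularity which is
visible to barcodes but not to the differential cycle. Next we build a
block joining halves of two such singularities at a small cost. In the
last step infinitely many blocks are arranged in a chain. In this
section the coordinates on $\R^3$ are $(x,y,t)$.

\subsubsection*{Step 1}
Let
$$
g(x,y,t)=
\begin{cases}
  \max\big(-|t|,\min(|t|,\min(x,y))\big) & \text{for } t\geq0,\\
  \max\big(-|t|,\min(|t|,\max(x,y))\big) & \text{for } t\leq0.
\end{cases}
$$
This function is PL, positively homogeneous and odd. Its gradient takes
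four values, the vertices of $P_0$. The first assertion below is a form
of the classical fact that the hedgehog of an odd function in $\R^3$ is
covered twice, with opposite orientations; cf.\ \cite{LLR}.

\begin{Lemma}
  \label{lemma:odd}
  The current $\D(g)$ has no mass over the origin. For every $q\in P_0$,
  the cone $\{g_q<0\}$ is disconnected.
\end{Lemma}

\begin{proof}
  The involution $\iota(w,p)=(-w,p)$ of $T^*\R^3$ sends Lagrangian cycles
  to Lagrangian cycles. It preserves the graph of $\nabla g$, because
  $\nabla g$ is even, and it reverses the orientation of the base. By
  uniqueness, $\iota_*\D(g)=-\D(g)$. Since $\iota$ is the identity on the
  fiber over the origin, the part of $\D(g)$ in this fiber vanishes.

  For the second assertion, consider the open cone
  $S=\{t<0,\ \max(x,y)<|t|\}$. On the part of $\p S$ where $t<0$, we have
  $g=|t|$ and
  $$
  g_q\geq(1-q_1-q_2-|q_3|)\,|t|>0 .
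  $$
  On the part where $t=0$, we have $x,y\leq0$ and
  $g_q=-q_1x-q_2y\geq0$. So $\{g_q<0\}$ does not meet $\p S$. However,
  $g_q$ is negative at $(-1,-1,-1)\in S$ and at $(1,1,0)\notin S$.
\end{proof}

\subsubsection*{Step 2}
For $0<\eps\leq1/2$, define PL functions of $(x,y,\tau)$ by
\begin{align*}
  Z&=\min\big(x,\ \max(y,\ x-1,\ x-2+\eps\tau)\big),\\
  V&=\min\big(\tau,\ 20/\eps-2\tau-\eps|x|-\eps|y|\big),\\
  B_\eps&=\max\big(-\tau,\ \min(V,Z)\big).
\end{align*}
For a fixed $\tau>0$, the graph of $B_\eps$ is a cliff with a zigzag,
rising from the level $-\tau$ to the level $\tau$. As $\tau$ grows, the
zigzag slowly closes up, and only then is the cliff removed. Here are the
properties we need.

\begin{itemize}
\item[(B1)] The function $B_\eps+\tau$ is non-negative, bounded by
  $2|\tau|$, and supported in
  $$
  \{\tau\geq0,\ x+\tau\geq0,\ |x|+|y|+\tau\leq20/\eps^2\}.
  $$
\item[(B2)] For $\tau\geq0$, we have $B_\eps=g(x,y,\tau)$ near
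  $(0,0,0)$ and $B_\eps=g(x-1,y,-\tau)$ near $(1,0,0)$.
\end{itemize}

The affine pieces of $B_\eps$ are of three types. The \emph{$X$-pieces}
are $x$, $x-1$ and $x-2+\eps\tau$. The \emph{$Y$-piece} is $y$. The
\emph{flat pieces} are $\pm\tau$ and the four functions
$20/\eps-2\tau\pm\eps x\pm\eps y$. We call a piece \emph{active} at a
point if the point lies in the closure of an open set where $B_\eps$
equals this piece.

\begin{itemize}
\item[(B3)] On the plane $\tau=0$, an $X$-piece can be active only on
  the lines $x=0$ and $x=1$, and the $Y$-piece only on the line $y=0$.
\item[(B4)] If the $Y$-piece is active at a point with $\tau>0$, then at
  most one flat piece is active there, and it is $\tau$ or $-\tau$.
\end{itemize}

Properties (B1) and (B2) are read off from the formulas. For (B3), note
that $|B_\eps|\leq\tau$ when $\tau\geq0$, and that the piece
$x-2+\eps\tau$ can be active only for $\tau\geq1/\eps$. For (B4), observe
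that where the $Y$-piece is active,
$$
|y|\leq\tau\quad\text{and}\quad 0\leq x-y\leq\min(1,\,2-\eps\tau).
$$
Thus $\tau\leq2/\eps$ and $|x|\leq\tau+1$. It follows that
$20/\eps-2\tau-\eps|x|-\eps|y|>\tau$, so the last four flat pieces are
not active. The pieces $\tau$ and $-\tau$ take different values and
cannot both be active.

\subsubsection*{Step 3}
For $k\geq1$, put $\eps_k=2^{-k}$. Choose $\delta_k>0$ inductively so that
the numbers $\rho_k=22\,\delta_k/\eps_k^2$ satisfy
$$
\rho_1\leq1\quad\text{and}\quad 4\rho_{k+1}\leq\delta_k .
$$
Set $x_k=\sum_{i\geq k}\delta_i$ and $v_k=(x_k,0,0)$, and let $O_k$ be the
open ball of radius $\rho_k$ centered at the origin. Then
$v_k\in O_k\setminus\overline{O}_{k+1}$. Define
$$
\beta_k(x,y,t)=\delta_k\,(B_{\eps_k}+\tau)
\Big(\frac{x-x_{k+1}}{\delta_k},\ \frac{y}{\delta_k},\
\frac{(-1)^kt}{\delta_k}\Big)
$$
and
$$
f=-|t|+\sum_{k\geq1}\beta_k,\qquad
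f^{(N)}=-|t|+\sum_{k=1}^N\beta_k .
$$
The $k$-th block joins $v_{k+1}$ to $v_k$, and consecutive blocks lie on
opposite sides of the plane $t=0$.

By (B1), $\beta_k$ is supported in $O_k\cap\{x+|t|\geq x_{k+1}\}$. For
$i\leq k-2$ we have $x_{i+1}\geq\delta_{k-1}\geq4\rho_k$, and so
$\beta_i$ vanishes on $O_k$. Hence, near every point of the shell
$O_k\setminus O_{k+1}$,
$$
f=h_k:=-|t|+\beta_{k-1}+\beta_k ,
$$
where $\beta_0=0$. On each side of the plane $t=0$, the function $h_k$
is $-|t|$ or a rescaled copy of one of the functions $B_\eps$. Thus it has
at most $20$ affine pieces, and their gradients are bounded
independently of $k$. In particular, $f$ is Lipschitz and PL away from the
origin. By (B2), for $k\geq2$ and small $(x,y,t)$,
\begin{equation}
  \label{eq:model}
  f\big(v_k+(x,y,t)\big)=g\big(x,y,(-1)^{k-1}t\big).
\end{equation}

\begin{Lemma}
  \label{lemma:shell}
  For $k\geq2$, the mass of $\D(h_k)$ over $O_k\setminus O_{k+1}$ is at
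  most $C(\rho_k+\eps_k)$, where $C$ is independent of $k$.
\end{Lemma}

\begin{proof}
  We use \eqref{eq:PL}. The number of cells is bounded, and the cells of
  positive dimension contribute at most $C\rho_k$. Let $v$ be a vertex in
  the shell. If $v=v_k$, it contributes nothing by \eqref{eq:model} and
  Lemma \ref{lemma:odd}. Otherwise, we claim that the values of
  $\nabla h_k$ near $v$ lie within distance $\eps_{k-1}$ from a plane. By
  \eqref{eq:vertex}, this will prove the lemma.

  If no $X$-piece is active at $v$, these values satisfy
  $|p_1|\leq\eps_{k-1}$. If no $Y$-piece is active, they satisfy
  $|p_2|\leq\eps_{k-1}$. Assume that pieces of both types are active. If
  $v$ were on the plane $t=0$, it would be one of the points $v_{k-1}$,
  $v_k$, $v_{k+1}$ by (B3), and only $v_k$ is in the shell. So $t\neq0$
  at $v$, and only one block is involved. By (B4), the values of
  $\nabla h_k$ are then within $\eps_{k-1}$ from the plane through
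  $(1,0,0)$, $(0,1,0)$ and one of the points $(0,0,\pm1)$.
\end{proof}

We can now prove (i). The function $f^{(N)}$ equals $-|t|$ outside $O_1$,
$h_k$ on the $k$-th shell for $k\leq N$, and $-|t|+\beta_N$ on
$O_{N+1}$. The first shell and the ball $O_{N+1}$ contribute a bounded
amount to the mass of $\D(f^{(N)})$, by Section \ref{sec:PL}. The other
shells contribute at most $C\sum_k(\rho_k+\eps_k)<\infty$. So the masses
are bounded over every compact set, uniformly in $N$. Since
$f^{(N)}\to f$ uniformly, $f$ is PL strongly approximable.

Furthermore, the $p$-coordinate is uniformly bounded on the supports of
the cycles $\D(f^{(N)})$. By the Federer--Fleming theorem, a subsequence
converges to a locally integral current satisfying (MA1)--(MA3). The
limit also satisfies (MA4), because $f^{(N)}=f$ outside $O_{N+1}$. Hence
$f$ is Monge--Amp\`ere.

To prove (ii), take a locally finite triangulation of
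$Q\setminus\{0\}$ on whose simplices $f$ is affine, and which has among
its vertices all points $v_k$ in the interior of $Q$. For almost all
$q\in P_0$, the values of $f_q$ at the vertices are distinct. They can
accumulate only at $f_q(0)=0$. Therefore, for every large $k$ and small
$\eta>0$, the set where $f_q$ is within $\eta$ from
$$
c_k=f_q(v_k)=-q_1x_k\neq0
$$
avoids the origin and contains no vertex other than $v_k$. By PL Morse
theory, the homology of the pair
$(\{f_q\leq c_k+\eta\},\{f_q\leq c_k-\eta\})$ is the reduced homology of
the lower link of $v_k$, shifted by one. This link is disconnected by
\eqref{eq:model} and Lemma \ref{lemma:odd}; note that $P_0$ is invariant
under $q_3\mapsto-q_3$. So $c_k$ is an endpoint of a bar. The numbers
$c_k$ are distinct, and hence $b(f_q|_Q)=\infty$. \qed

\section{Proof of Theorem \ref{thm:extrema}}
\label{sec:extrema}

For a smooth function, one would compute the index of the gradient along
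a level curve surrounding the extremum. We do the same for the
current. The first step expresses the multiplicity as a winding number,
the second produces suitable curves, the third describes the part of $T$
lying over them, and the fourth evaluates the winding number. Replacing
$f$ by $-f$ if necessary, we only need to consider maxima.

\subsubsection*{Step 1}
Let $\alpha_q=d\arg(p-q)$, a one-form on $\{p\neq q\}$ of norm
$|p-q|^{-1}$. Almost every $q$ has the following properties.
\begin{itemize}
\item[(a)] The slice $T_q$ is finite over compact subsets of $U$.
\item[(b)] The function $|p-q|^{-1}$ is $\|T\|$-integrable over compact
  subsets of $U$.
\item[(c)] For all Lipschitz functions $\varphi$ with compact support in
  $U$,
  $$
  T\big(d(\varphi\circ\pi)\wedge\alpha_q\big)=-2\pi\,T_q(\varphi),
  $$
  where the differential is taken along $\Sigma$.
\end{itemize}
Property (b) follows from (MA3) and Fubini's theorem. To check (c), let
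$\chi\in C_c^\infty(\R^2)$. The form $\alpha=\int\chi(q)\,\alpha_q\,dq$
is smooth and bounded, and $d\alpha=2\pi\chi\,dp_1\wedge dp_2$. For a
smooth $\varphi$ we have $T(d(\varphi\alpha))=0$ by (MA1) and (MA3). This
is (c) integrated against $\chi$. So for almost all $q$, (c) holds for a
countable $C^1$-dense family of functions $\varphi$, and by (b) for all
smooth ones. It extends to Lipschitz functions by mollification, since
the differentials along $\Sigma$ converge weakly-$*$.

Fix $q$ with these properties. Replacing $f$ by $f_q$, we may assume that
$q=0$. Let $z$ be a strict local maximum of $f$. Choose a closed disk
$D\subset U$ centered at $z$ such that $f<f(z)$ on $D\setminus\{z\}$ and
$T_0$ has no atoms in $D\setminus\{z\}$.

\subsubsection*{Step 2}
Set $s_0=\max_{\p D}f$ and $s_1=f(z)$. For $s\in(s_0,s_1)$, take the
component of $\{f>s\}\cap D$ containing $z$ and fill in its holes. That
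is, let $V_s$ be the complement of the unbounded component of its
complement. Then $V_s\subset D$ is open and connected, $\R^2\setminus V_s$
is connected, $f=s$ on $\p V_s$, and $\overline{V}_{s'}\subset V_s$ for
$s<s'$. Put
$$
w(x)=\sup\{s\mid x\in V_s\},
$$
with $w(x)=s_0$ if there is no such $s$. Observe that
\begin{equation}
  \label{eq:between}
  \text{every $s$ strictly between $w(x)$ and $w(x')$ is a value of $f$
    on $[x,x']\cap D$,}
\end{equation}
because the segment $[x,x']$ crosses $\p V_s$.

By Lemma \ref{lemma:BKK}, there is a closed set $A\subset D$ such that
$f|_A$ is Lipschitz and $G=(s_0,s_1)\setminus f(D\setminus A)$ has positive
measure. Define
$$
\Theta(s)=|G\cap(-\infty,s)|\quad\text{and}\quad W=\Theta\circ w .
$$

\begin{Lemma}
  \label{lemma:W}
  The function $W$ is Lipschitz and supported in $D$, and
  $\nabla W=\nabla f$ almost everywhere on $\{\nabla W\neq0\}$. For almost
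  all $\sigma\in(0,|G|)$, the level $\Gamma=W^{-1}(\sigma)$ is a
  rectifiable Jordan curve whose interior is $\{W>\sigma\}\ni z$.
\end{Lemma}

\begin{proof}
  By \eqref{eq:between}, $|W(x)-W(x')|\leq|f(A\cap[x,x'])|$. Hence $W$ is
  Lipschitz. Again by \eqref{eq:between}, $w$ is constant near every point
  where $s_0<w<s_1$ and $w\neq f$. So $W=\Theta\circ f$ on
  $\{\nabla W\neq0\}$, and there $\nabla W=\Theta'(f)\nabla f=\nabla f$
  almost everywhere.

  In the sphere $\R^2\cup\{\infty\}$, each of the closed sets
  $\{W\geq\sigma\}$ and $\{W\leq\sigma\}$ is a nested intersection of
  continua, namely of the sets $\overline{V}_s$ or of the complements of
  the sets $V_s$. So both are connected. Since the sphere is unicoherent,
  their intersection $\Gamma$ is connected. It separates $z$ from
  $\infty$, and it remains to apply Lemma \ref{lemma:ABC}.
\end{proof}

Let $N_\sigma$ be the slice of $T$ by $W\circ\pi$ at $\sigma$. For almost
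all $\sigma\in(0,|G|)$, this is an integral one-cycle of finite mass lying
over $\Gamma$. By (b) and the coarea formula,
\begin{equation}
  \label{eq:avoid}
  \int|p|^{-1}\,d\|N_\sigma\|<\infty .
\end{equation}
Apply (c) to $\varphi=\psi\circ W$, where $\psi$ is smooth and
$\psi(0)=0$. We get
$$
\int\psi'(\sigma)\,N_\sigma(\alpha_0)\,d\sigma
=-2\pi\int\psi'(\sigma)\,T_0(\{W>\sigma\})\,d\sigma .
$$
Thus, for almost all $\sigma$,
\begin{equation}
  \label{eq:winding}
  N_\sigma(\alpha_0)=-2\pi\,T_0(\{z\}).
\end{equation}

\subsubsection*{Step 3}
Write $\Sigma=\Sigma_0\cup\Sigma_1\cup\Sigma_2$, up to a null set,
according to the rank of $\pi$ on the approximate tangent plane. The
differential of $W\circ\pi$ along $\Sigma$ vanishes on vertical vectors,
since $W$ is Lipschitz. Hence $\Sigma_0$ does not contribute to
$N_\sigma$, and the tangent lines to the part of $N_\sigma$ in $\Sigma_1$
are vertical.

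By (MA4), the part of $T$ on $\Sigma_2$ is the graph of $\nabla f$ with
multiplicity one. So the part of $N_\sigma$ in $\Sigma_2$ is the lift of
$\Gamma$ to this graph, with multiplicity one and with non-vertical
tangent lines. By Lemma \ref{lemma:W}, at almost every point of $\Gamma$
we have $p=\nabla W\neq0$, and the oriented unit tangent to $\Gamma$ is
$Jp/|p|$. Here $J$ is a fixed rotation by a right angle.

The Lagrangian condition enters the proof through the next lemma.

\begin{Lemma}
  \label{lemma:straight}
  For almost all $\sigma$, the tangent lines to $N_\sigma$ are parallel at
  $\CH^1\times\CH^1$-almost all pairs of points of
  $N_\sigma\cap\Sigma_1$ lying in the same fiber of $\pi$.
\end{Lemma}

\begin{proof}
  Up to a null set, the part of $\Sigma_1$ where $d(W\circ\pi)\neq0$ is
  covered by countably many bi-Lipschitz images of compact planar sets,
  $$
  (\sigma,y)\mapsto\big(X(\sigma,y),\,P(\sigma,y)\big),
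  \quad\text{with}\quad W(X(\sigma,y))=\sigma ;
  $$
  see \cite[3.2.2]{Fe}. Almost everywhere on such a set, $\p_yX=0$ and
  $\p_\sigma X\neq0$. The slice is tangent to $(0,\p_yP)$, and
  $\langle\p_\sigma X,\p_yP\rangle=0$ by (MA2).

  Take two such parametrizations $(X,P)$ and $(X',P')$, possibly equal,
  and let
  $$
  E=\{(\sigma,y,y')\mid X(\sigma,y)=X'(\sigma,y')\}.
  $$
  Two Lipschitz curves have the same derivative at almost every moment
  when they coincide. Fixing $(y,y')$ and varying $\sigma$, we see that
  $\p_\sigma X=\p_\sigma X'$ almost everywhere on $E$. At almost every
  point of $E$, the planar vectors $\p_yP$ and $\p_{y'}P'$ are thus
  orthogonal to the same non-zero vector, and hence parallel. The lemma
  follows from Fubini's theorem.
\end{proof}

\subsubsection*{Step 4}
Fix $\sigma$ for which all of the above holds. Decompose $N_\sigma$,
without loss of mass, into at most countably many simple closed
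rectifiable curves; see \cite[4.2.25]{Fe}. By Lemma
\ref{lemma:straight}, every arc of such a loop contained in a fiber of
$\pi$ is a straight segment. In particular, no loop is contained in a
fiber.

The projections of the loops are closed curves in $\Gamma$. As currents
they add up to $[\Gamma]$, and by Step 3 their lengths add up to the
length of $\Gamma$. So there is no cancellation, and each projection
covers $\Gamma$ at least once. It follows that there is exactly one loop
$\theta\mapsto(x(\theta),p(\theta))$, and that $x(\theta)$ goes
monotonically once around $\Gamma$. Moreover, $p(\theta)$ never vanishes,
for otherwise the integral \eqref{eq:avoid} would diverge. Thus
$N_\sigma(\alpha_0)/2\pi$ is the winding number of $p(\theta)$ about the
origin.

Over each point of $\Gamma$, the vector $p(\theta)$ is a single point or
runs over a segment which misses the origin. Hence, over a neighborhood of
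this point in $\Gamma$, it stays in an open half-plane. Using a partition
of unity, we obtain a continuous vector field $e$ along $\Gamma$ and a
constant $c>0$ such that
$$
\big\langle e(x(\theta)),\,p(\theta)\big\rangle\geq c\,|p(\theta)|
\quad\text{for all $\theta$.}
$$
Therefore $p$ and $e$ have the same winding number. By Step 3, the unit
tangent to $\Gamma$ has inner product at least $c$ with $Je$ almost
everywhere.

Now mollify the arc length parametrization of $\Gamma$ at a small
scale. The velocity of the resulting curve has positive inner product with
$Je$. The curve is simple: on short arcs of a fixed length it moves
monotonically in a fixed direction, and it is uniformly close to
$\Gamma$. By Hopf's Umlaufsatz, the winding number of $Je$, and hence that
of $p$, is $\pm1$. We conclude from \eqref{eq:winding} that
$T_0(\{z\})=\pm1$. \qed

\end{document}
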